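\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
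\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Chambers of Lorentzian lattices and\\[1mm]
automorphisms of hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a projective hyperk\"ahler manifold of Picard number at least three has a Zariski dense group of biregular automorphisms, and is isomorphic to each of its hyperk\"ahler birational models, unless its N\'eron--Severi lattice belongs to a finite list depending only on the deformation class. This extends the Nikulin--Vinberg locus from birational to biregular automorphisms. As a consequence, in every non-isotrivial family of projective hyperk\"ahler manifolds, the fibres with a biregular automorphism of positive entropy are dense. No assumption on $b_2$ is needed. This answers a question of Amerik, Soldatenkov and Verbitsky. The main step is to show that congruence subgroups act transitively on the chambers of a Lorentzian lattice of large discriminant.
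\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the locus in the moduli space where a projective hyperk\"ahler manifold has few biregular automorphisms. We begin with the statements; the definitions are collected in Sections \ref{sec_lat} and \ref{sec_hk}. Fix a deformation class of hyperk\"ahler manifolds and an integer $N\ge1$ such that all primitive MBM classes $z$ satisfy $q(z)\ge -N$. We write $\Aut(M)\subset\Bir(M)$ for the biregular and the birational automorphism groups of a manifold $M$ in this class.

\begin{theorem}\label{thm_large}
Let $M$ be projective, with $\rho=\rk\NS(M)\ge3$. Assume that
\[
\eps:=e^{25\rho^2}N\,|\disc\NS(M)|^{-1/\rho}\le1 .
\]
\begin{enumerate}
\item The Zariski closure of the image of $\Aut(M)$ in $\rmO(\NS(M)\otimes\bbC)$ contains $\SO(\NS(M)\otimes\bbC)$. In particular, $\Aut(M)$ contains an element of positive entropy and a non-abelian free subgroup.
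\item Every hyperk\"ahler manifold birational to $M$ is isomorphic to $M$.
\item For every $k\ge1$, the groups $\Aut(M)$ and $\Bir(M)$ have the same image in $\mathrm{GL}(H^2(M,\bbZ/k))$.
\item The critical exponent of $\Aut(M)$, acting on the hyperbolic space of $\NS(M)$, is at least $\rho-2-\eps^{1/8}$. (It never exceeds $\rho-2$.)
\end{enumerate}
\end{theorem}

The hypothesis $\eps\le1$ excludes only finitely many lattices in each deformation class. This has the following consequence for the moduli space $\MM_h$ of manifolds polarized by a class $h$. That space has dimension $b_2-3$, so there is nothing to say when $b_2=3$.

\begin{theorem}\label{thm_main}
Let $b_2\ge4$. There are finitely many special subvarieties $\XX_i\subset\MM_h$ of codimension at least two, with union $\XX$, and countably many special divisors $\YY_j\subset\MM_h$, such that the following holds.
\begin{enumerate}
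\item Let $[M]\in\MM_h$ and $\rk\NS(M)\ge3$. Suppose that one of the conclusions 1--3 of Theorem \ref{thm_large} fails, as it does when $\Aut(M)$ is finite. Then there is a unique $i$ such that $[M]\in\XX_i$ and $\NS(M)$ is isometric to the N\'eron--Severi lattice of a very general point of $\XX_i$.
\item The family $\{\YY_j\}$ is strongly dense. It consists of the divisors $v^\perp$ for all primitive negative $v\in h^\perp$ such that $-q(v)$ avoids a certain set of integers of density zero.
\item If $[M]\in\YY_j\setminus\XX$, then $\Aut(M)$ contains an element of positive entropy.
\end{enumerate}
\end{theorem}

This strengthens the main theorem of Amerik, Soldatenkov and Verbitsky \cite[Theorem 1.1]{ASV}. There the first part concerns manifolds with finite $\Bir(M)$, the divisors are constructed for $b_2\ge6$, and the third part gives an automorphism of infinite order over an unspecified open subset of each $\YY_j$. Denisi, Oguiso, Onorati, Rizzo and Viktorova \cite{DOORV} extended the first part to manifolds for which $\Bir(M)$ has zero entropy. For K3 surfaces with $\rho\ge3$, Nikulin \cite{Ni2} proved that, apart from finitely many lattices, no non-zero divisor class has a finite orbit under the automorphism group.

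These results rest on the finiteness theorems of Nikulin and Vinberg for reflection groups. The walls of the ample cone need not be mirrors of integral reflections, and our argument does not use reflections. We construct in every chamber a function with small Rayleigh quotient, and the spectral gap of congruence subgroups then leaves room for only one orbit of chambers. The spectral gap was applied to reflection groups in \cite{LMR} and \cite{ABSW}; see also \cite{DV} for non-separation of mirrors in congruence manifolds. We obtain two corollaries.

\begin{corollary}\label{cor_main}
Let $\{M_t\}_{t\in B}$ be a smooth non-isotrivial family of projective hyperk\"ahler manifolds over a connected complex manifold. Then for $t$ in a dense subset of $B$ the group $\Aut(M_t)$ contains an element of positive entropy. If the very general fibre has Picard number at least two, or the period map has generic rank at least two, then a dense set of fibres satisfies the hypotheses of Theorem \ref{thm_large}.
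\end{corollary}

Density of the fibres with infinite $\Bir(M_t)$ is due to Oguiso \cite{Og} for K3 surfaces, to Denisi, Onorati, Rizzo and Viktorova \cite{DORV} for the known deformation types, and to \cite{ASV} for $b_2\ge6$. Birational maps of positive entropy were obtained in \cite{DOORV}, again for $b_2\ge6$. The authors of \cite{ASV} asked in their Remark 1.3 whether $\Bir$ can be replaced by $\Aut$, and they expected the condition on $b_2$ to be unnecessary. Corollary \ref{cor_main} settles both points.

\begin{corollary}\label{cor_models}
The number of isomorphism classes of hyperk\"ahler manifolds birational to a projective hyperk\"ahler manifold $M$ is bounded by a constant depending only on the deformation class of $M$.
\end{corollary}

For an individual $M$, the finiteness of this number was deduced from the boundedness of MBM classes by Markman and Yoshioka \cite{MY}.

\begin{remark}
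The condition $\rho\ge3$ in Theorem \ref{thm_large} is necessary, since an isotropic binary lattice has a finite orthogonal group, whatever its discriminant. One also has to remove $\XX$ in part 3 of Theorem \ref{thm_main}. Indeed, by \cite[\S\S1.12, 1.14]{Ni1} an even binary Lorentzian lattice embeds primitively into $U\oplus E_8(-1)$, and its primitive embedding into the K3 lattice is unique up to isometry. So for K3 surfaces every special divisor contains the period of a surface with $\NS\simeq U\oplus E_8(-1)$. Such a surface has a finite automorphism group \cite{Ni2}.
\end{remark}

\subsection{Lattices and hyperbolic spaces}\label{sec_lat}

Lattices are integral and non-degenerate, with form $(\cdot,\cdot)$ and $q(v)=(v,v)$; sublattices are allowed to be degenerate. There are finitely many lattices of given rank and discriminant. One lattice has finitely many embeddings into another, up to isometries of the latter \cite[Satz 30.2]{Kn}.

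Let $S$ be Lorentzian, that is, of signature $(1,n)$, and put $\rho=n+1$. Choose a component $\CC$ of $\{q>0\}\subset S\otimes\bbR$, and let $\rmO^+(S)$ be its stabilizer in $\rmO(S)$. This group acts on the hyperbolic space $\bbH=\{x\in\CC\mid q(x)=1\}$, with finite covolume if $n\ge2$. A point $x\in\bbH$ defines the Euclidean structure
\[
\langle u,v\rangle_x=2(u,x)(v,x)-(u,v),\qquad |v|_x^2=\langle v,v\rangle_x ,
\]
for which $S$ has Gram determinant $|\disc S|$. We have
\begin{equation}\label{eq_norm}
|v|_x^2\ge(v,x)^2,\qquad |v|_x^2\ge-q(v).
\end{equation}
An \emph{$N$-wall} is a hyperplane $z^\perp\cap\bbH$ with $z\in S$ and $-N\le q(z)<0$. At its points $|z|_x^2\le N$, so the $N$-walls are locally finite. The components of the complement of their union are the \emph{$N$-chambers}.

For $n\ge2$, we call $\Gamma\subset\rmO^+(S)$ a \emph{congruence subgroup} if it contains the image of a congruence subgroup of $\Spin(S\otimes\bbQ)$. Such a group has finite index, and its level three subgroup is a torsion-free congruence subgroup.

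\begin{theorem}[Selberg, Jacquet--Langlands, Burger--Sarnak \cite{BS}]\label{thm_gap}
Let $n\ge2$ and let $\Gamma$ be a torsion-free congruence subgroup. Every $u\in W^{1,2}(\Gamma\backslash\bbH)$ with $\int u=0$ satisfies $\int|\nabla u|^2\ge\frac3{16}\int u^2$.
\end{theorem}

For $n=2$ this is Selberg's bound, transferred to quaternion algebras. The restriction theorem of \cite{BS}, applied to the spin group of a ternary Lorentzian subspace, extends it to all $n$.

The critical exponent $\delta$ of a discrete group $G$ of isometries of $\bbH$ is the abscissa of convergence of $\sum_{g\in G}e^{-s\,\mathrm{dist}(x,gx)}$. For torsion-free $G$, the bottom of the $L^2$-spectrum of $G\backslash\bbH$ equals $\delta(n-1-\delta)$ if $\delta\ge(n-1)/2$, and $(n-1)^2/4$ otherwise \cite{Su}.

\subsection{Hyperk\"ahler manifolds and their moduli}\label{sec_hk}

Hyperk\"ahler manifolds are compact and irreducible holomorphically symplectic. The lattice $\Lambda=H^2(M,\bbZ)$ carries the Beauville--Bogomolov--Fujiki form $q$ of signature $(3,b_2-3)$. We identify these lattices across the deformation class by parallel transport. The monodromy group $\Mon\subset\rmO(\Lambda)$ has finite index \cite{Ve}.

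For a primitive Lorentzian sublattice $L\subset\Lambda$ put
\[
\DD_L=\{\sigma\in\bbP(L^\perp\otimes\bbC)\mid q(\sigma)=0,\ (\sigma,\bar\sigma)>0\}.
\]
Let $h\in\Lambda$ be primitive with $d=q(h)>0$. Write $\Lambda_h=h^\perp$ and $\DD_h=\DD_{\bbZ h}$, and let $\Mon_h$ be the stabilizer of $h$. As in \cite{ASV}, the moduli space is the quasi-projective variety $\MM_h=\DD_h/\Mon_h$. A manifold with $h\in\NS(M)$ defines a point $[M]\in\MM_h$. The \emph{special subvarieties} are the images of the $\DD_L$ with $h\in L$, and have codimension $\rk L-1$. A family of divisors is \emph{strongly dense} if the preimage of its union under every non-constant holomorphic map from a disc is dense. A family of manifolds is \emph{non-isotrivial} if its period map is not locally constant.

Let $M$ be projective, let $S=\NS(M)$, and let $\CC$ contain the ample classes. We use the following facts.
\begin{itemize}
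\item[(A)] The MBM classes form a $\Mon$-invariant set of negative vectors of $\Lambda$, and the ample cone is a component of the complement in $\CC$ of the hyperplanes $z^\perp$, where $z\in S$ is MBM \cite{AV1}. The squares of primitive MBM classes are bounded; see \cite{AV2} for $b_2\ge5$ and Section \ref{sec_four} for $b_2=4$. Hence the ample cone contains an $N$-chamber.
\item[(B)] A birational map of hyperk\"ahler manifolds induces a Hodge isometry which is a parallel transport operator. Every such isometry respects the positive cones. If it takes some ample class to an ample class, it is induced by an isomorphism \cite[Theorems 1.3, 3.1 and Section 4]{Ma}.
\end{itemize}

Let $\Gamma_k$ be the group of all $g\in\Mon$ that act trivially on $S^\perp$ and on $\Lambda/k\Lambda$. Its elements are Hodge isometries, and we regard it as a subgroup of $\rmO^+(S)$. It has finite index, because an isometry of $S$ acting trivially on $S^*/S$ extends to $\Lambda$ by the identity on $S^\perp$.

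\begin{lemma}\label{lem_csp}
If $\rk S\ge3$, then $\Gamma_k$ is a congruence subgroup.
\end{lemma}

\begin{proof}
We have $b_2\ge5$, so $\Spin(\Lambda\otimes\bbQ)$ is absolutely almost simple, isotropic over $\bbQ$, and of real rank at least two. By Raghunathan \cite{Ra} its congruence kernel is central. Its group of real points is not simply connected, so this kernel is trivial \cite[Theorems 2 and 3]{PR}. Thus every arithmetic subgroup contains a congruence subgroup. Apply this to the preimage of the level $k$ subgroup of $\Mon$, and intersect with $\Spin(S\otimes\bbQ)$, which acts trivially on $S^\perp$.
\end{proof}

\section{Chambers of a Lorentzian lattice}\label{sec_chambers}

In this section $S$ is any Lorentzian lattice of rank $\rho=n+1\ge3$, and $N\ge1$ is arbitrary. We put
\[
D=|\disc S|^{1/\rho},\qquad \eps=e^{25\rho^2}N/D,
\]
and assume throughout that $\eps\le1$. The Laplacian on $\bbH$ is $\Delta=\dv\nabla$.

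\subsection{A point far from the walls}

The polyhedron in the next proof is modelled on the one in Voronoi's theory of perfect forms.

\begin{proposition}\label{prop_deep}
Every $N$-chamber $P$ contains a point $x$ with $|v|_x^2\ge D/3$ for all non-zero $v\in S$.
\end{proposition}

\begin{proof}
Put $T=D/3\ge N$. Choose $x_0\in P$ not orthogonal to any non-zero vector of $S$, and define
\begin{gather*}
A=\{v\in S\mid q(v)\ge-T,\ (v,x_0)>0\},\\
\Pi=\{y\in S\otimes\bbR\mid (v,y)\ge1\text{ for all }v\in A\}.
\end{gather*}
Only finitely many $v\in A$ have $(v,x_0)\le1$, since these satisfy $|v|_{x_0}^2\le2+T$. So $\Pi$ contains a multiple of $x_0$. As $A\supset S\cap\CC$ and $\overline\CC$ is self-dual, $\Pi\subset\overline\CC$. Thus $\Pi$ is a non-empty closed convex set containing no line, and it has an extreme point $y$.

We claim that $\Pi$ contains a point with $0<q\le1/T$. If $q(y)=0$, take $y+sx_0$ with small $s>0$. Suppose that $q(y)>0$, and let $V\subset\CC$ be a compact convex neighbourhood of $y$. If $v\in A$ and $(v,\cdot)\le1$ somewhere on $V$, then $(v,\cdot)=1$ somewhere on $V$. Together with $q(v)\ge-T$, this confines $v$ to a finite set. So near $y$ the set $\Pi$ is defined by finitely many of its inequalities. Since $y$ is extreme, there are linearly independent $v_1,\dots,v_\rho\in A$ with $(v_i,y)=1$. Hadamard's inequality at the point $y/\sqrt{q(y)}$ gives
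\[
(3T)^\rho=|\disc S|\le\prod_i\Big(\frac2{q(y)}-q(v_i)\Big)\le\Big(\frac2{q(y)}+T\Big)^\rho .
\]
Hence $q(y)\le1/T$, and the claim follows.

Take $y'\in\Pi$ with $0<q(y')\le1/T$, and put $x=y'/\sqrt{q(y')}$. Every $N$-wall is orthogonal to a vector of $A$, and this vector is positive on both $x_0$ and $x$. So $x\in P$. For a non-zero $v\in S$, either $-q(v)>T$, or one of $\pm v$ lies in $A$ and $(v,x)^2\ge T$. In both cases $|v|_x^2\ge T$ by \eqref{eq_norm}.
\end{proof}

\subsection{Covolumes of sublattices}

For a primitive sublattice $L\subset S$ of rank $i$, define a smooth function on $\bbH$ by
\[
\ell_L(x)=\tfrac12\log\det\big(\langle\cdot,\cdot\rangle_x|_L\big)-\tfrac i2\log D .
\]
Thus $\ell_0=\ell_S=0$. Write $L\vee L'$ for the saturation of $L+L'$. The standard inequality for covolumes in a Euclidean lattice \cite[Lemma 5.6]{EMM} reads
\begin{equation}\label{eq_submod}
\ell_{L\cap L'}+\ell_{L\vee L'}\le\ell_L+\ell_{L'} .
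\end{equation}

\begin{lemma}\label{lem_laplace}
If $0<i<\rho$, then $|\nabla\ell_L|\le1$ and $\Delta\ell_L\ge7/8$.
\end{lemma}

\begin{proof}
Fix $x$ and use the Euclidean structure $\langle\cdot,\cdot\rangle_x$. Let $\theta\in x^\perp$ be a unit vector and $x_t=x\cosh t+\theta\sinh t$ the corresponding geodesic. Let $\xi,\eta$ be the orthogonal projections of $x,\theta$ to $L\otimes\bbR$. For $u\in L$ we have $(u,x_t)=\langle u,\xi\cosh t-\eta\sinh t\rangle$. So in an orthonormal basis of $L\otimes\bbR$ the form $\langle\cdot,\cdot\rangle_{x_t}$ has matrix $I+E$, where
\[
E=-2t(\xi\eta^\top+\eta\xi^\top)+2t^2(\xi\xi^\top+\eta\eta^\top)+O(t^3).
\]
From $\log\det(I+E)=\tr E-\frac12\tr E^2+O(t^3)$ we get
\[
\ell_L(x_t)-\ell_L(x)=-2t\langle\xi,\eta\rangle
+t^2\big(|\xi|^2+|\eta|^2-2\langle\xi,\eta\rangle^2-2|\xi|^2|\eta|^2\big)+O(t^3).
\]
Put $a=|\xi|^2=\langle\xi,x\rangle\in[0,1]$. When $\theta$ runs through an orthonormal basis of $x^\perp$, we have $\sum|\eta|^2=i-a$ and $\sum\langle\xi,\eta\rangle^2=\sum\langle\xi,\theta\rangle^2=a-a^2$. Therefore
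\[
|\nabla\ell_L|^2=4a(1-a)\le1,\qquad
\Delta\ell_L=2\big((1-a)i+a(\rho-i)-4a(1-a)\big).
\]
Both $i$ and $\rho-i$ are positive, and one of them is at least $2$ because $\rho\ge3$. So for $b=a$ or $b=1-a$ we have
$\Delta\ell_L\ge2\big(1+b-4b(1-b)\big)=8(b-\tfrac38)^2+\tfrac78$.
\end{proof}

\subsection{A superharmonic height function}

We combine the $\ell_L$ into one function. It is a $C^2$ variant of the height functions of Eskin--Margulis--Mozes \cite{EMM} and Benoist--Quint \cite{BQ}. Put
\[
\kappa=11\rho,\qquad R=\tfrac12\log(D/N)-\kappa\rho=\tfrac32\rho^2-\tfrac12\log\eps>0 .
\]

\begin{proposition}\label{prop_height}
There is an $\rmO^+(S)$-invariant $C^2$ function $F$ on $\bbH$ such that:
\begin{enumerate}
\item $|\nabla F|\le1$ and $\Delta F\le-1/2$ wherever $F>0$;
\item $F\ge R$ on every $N$-wall;
\item every $N$-chamber contains a point where $F<0$.
\end{enumerate}
\end{proposition}

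\begin{proof}
For each primitive $L\subset S$, including $0$ and $S$, put
\[
\varphi_L=-\ell_L-\kappa\,i(\rho-i),\qquad i=\rk L .
\]
On a compact subset of $\bbH$ only finitely many $\varphi_L$ exceed a given constant, because $\bigwedge^iS$ is discrete. Let $\Phi=\max_L\varphi_L$. Write $s_+=\max(s,0)$, and define $F$ by the equation
\begin{equation}\label{eq_F}
\sum_L y_L^3=\kappa^3,\qquad y_L=(\varphi_L-F)_+ .
\end{equation}
The sum $\sum_L(\varphi_L(x)-s)_+^3$ is locally finite and $C^2$ in $(x,s)$, and its $s$-derivative is negative wherever the sum is positive. So \eqref{eq_F} has a unique solution. It is invariant and $C^2$, and $\Phi-\kappa\le F<\Phi$.

At any point, the sublattices with $y_L>0$ form a flag. Suppose, on the contrary, that two of them, $L$ and $L'$, are not nested. Let $i,j,k$ be the ranks of $L,L',L\cap L'$. Then $k<\min(i,j)$, and \eqref{eq_submod} gives the contradiction
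\[
2\Phi\ge\varphi_{L\cap L'}+\varphi_{L\vee L'}
\ge\varphi_L+\varphi_{L'}+2\kappa(i-k)(j-k)>2F+2\kappa\ge2\Phi .
\]

At a point where $F>0$ we have $y_0=y_S=0$. So at most $n$ of the $y_L$ are non-zero, and Lemma \ref{lem_laplace} applies to the corresponding sublattices. Differentiating \eqref{eq_F}, we find
\begin{gather*}
\sum y_L^2(\nabla\varphi_L-\nabla F)=0,\\
\Delta F\sum y_L^2=\sum y_L^2\,\Delta\varphi_L+2\sum y_L|\nabla\varphi_L-\nabla F|^2 .
\end{gather*}
The first identity gives $|\nabla F|\le1$. Since $y_L\le\kappa$, we have $\sum y_L^2\ge\kappa^2$, and so
\[
\sum y_L\le\Big(n\sum y_L^2\Big)^{1/2}\le\frac{\sqrt n}{\kappa}\sum y_L^2\le\frac1{22}\sum y_L^2 .
\]
The second identity now gives $\Delta F\le-\frac78+\frac8{22}<-\frac12$.

On an $N$-wall $z^\perp$, with $z$ primitive, we have $|z|_x^2\le N$. There
\[
F\ge\varphi_{\bbZ z}-\kappa\ge\tfrac12\log(D/N)-\kappa(\rho-1)-\kappa=R .
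\]

Finally, let $x$ be as in Proposition \ref{prop_deep}, and let $L$ have rank $0<i<\rho$. By Minkowski's theorem, $L$ contains a non-zero vector $v$ with $|v|_x^2\le iDe^{2\ell_L(x)/i}$. Hence $-\ell_L(x)\le\frac i2\log(3i)\le\kappa\,i(\rho-i)$. So $\Phi(x)=0$ and $F(x)<0$.
\end{proof}

\subsection{Transitivity on chambers}

\begin{theorem}\label{thm_lattice}
Let $\rho\ge3$ and $\eps\le1$. Every congruence subgroup $\Gamma\subset\rmO^+(S)$ acts transitively on the $N$-chambers. The stabilizer $\Gamma_P$ of an $N$-chamber $P$ has critical exponent at least $\rho-2-\eps^{1/8}$.
\end{theorem}

\begin{proof}
We may assume that $\Gamma$ is torsion-free, so that $X=\Gamma\backslash\bbH$ is a complete manifold of finite volume. For an $N$-chamber $P$ put
\[
\Omega=\Gamma_P\backslash\big(P\cap\{F<R\}\big).
\]
As $\Gamma$ permutes the chambers, $\Omega$ embeds as an open subset into $X$, and also into $\Gamma_P\backslash\bbH$. By parts 3 and 2 of Proposition \ref{prop_height}, it is non-empty and $F=R$ on its boundary.

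We first show that most of $\Omega$ lies far below the level $R$. Let $\beta\colon\bbR\to[0,1]$ be smooth, non-increasing, and zero near $[R,\infty)$. Consider the vector field
\[
Z=(e^{F/4}-1)_+\,\beta(F)\,\nabla F
\]
on $\Omega$, extended by zero to $X$. It is bounded and locally Lipschitz. At the points of $\Omega$ where $F>0$, part 1 of Proposition \ref{prop_height} gives
\[
\dv Z\le\beta(F)\Big(\tfrac14e^{F/4}-\tfrac12(e^{F/4}-1)\Big)=\tfrac14\beta(F)\,(2-e^{F/4}).
\]
On $\{F\le0\}$ we have $\dv Z=0$ almost everywhere, so the same bound holds there. Choose compactly supported functions $0\le\chi_j\le1$ on $X$ with $\chi_j\to1$ and $\sup|\nabla\chi_j|\to0$. Since the volume is finite, $\int\chi_j\dv Z=-\int\langle\nabla\chi_j,Z\rangle\to0$. It follows that $\int_\Omega\beta(F)(2-e^{F/4})\ge0$. Letting $\beta$ tend to $1$ on $(-\infty,R)$, we obtain
\[
\int_\Omega e^{F/4}\le2\vol\Omega .
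\]
Since $R-1\ge\frac{25}2-\frac12\log\eps$, this implies
\[
\frac{\vol(\Omega\cap\{F\ge R-1\})}{\vol\Omega}\le2e^{-25/8}\eps^{1/8}<\frac{\eps^{1/8}}{11}.
\]
Let $u_P$ be equal to $\min(1,R-F)$ on $\Omega$ and to zero elsewhere. It is a non-zero $1$-Lipschitz function, equal to $1$ on $\Omega\cap\{F<R-1\}$. Therefore
\begin{equation}\label{eq_rayleigh}
\int|\nabla u_P|^2\le\frac{\eps^{1/8}}{10}\int u_P^2 .
\end{equation}

If $P$ and $P'$ were in different $\Gamma$-orbits, $u_P$ and $u_{P'}$ would be non-zero on disjoint open subsets of $X$. Some non-zero linear combination of them would have integral zero and would still satisfy \eqref{eq_rayleigh}. As $\frac1{10}<\frac3{16}$, this contradicts Theorem \ref{thm_gap}.

Now view $u_P$ as a function on $\Gamma_P\backslash\bbH$. By \eqref{eq_rayleigh}, the bottom of the spectrum of this manifold is at most $\eps^{1/8}/10<(n-1)^2/4$. So the critical exponent $\delta$ of $\Gamma_P$ satisfies $\delta\ge1/2$ and $\delta(n-1-\delta)\le\eps^{1/8}/10$. Hence $n-1-\delta\le\eps^{1/8}$.
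\end{proof}

\begin{remark}
The hypothesis has the form $|\disc S|\ge c(\rho)N^\rho$, and the exponent of $N$ cannot be lowered. Indeed, any $S$ has a bounded $N$-chamber once $N$ is large, and the stabilizer of that chamber is finite. Multiplying both the form and $N$ by $k$ preserves the chambers and multiplies the discriminant by $k^\rho$. We have not optimized $c(\rho)$.
\end{remark}

\section{Special subvarieties}

\subsection{MBM classes when $b_2=4$}\label{sec_four}

The bound of \cite{AV2} assumes $b_2\ge5$, so we include an argument for the remaining case. It relies on the cone theorem, which was used to study ample cones of hyperk\"ahler manifolds in \cite{HT}.

\begin{lemma}
If $b_2=4$, the squares of primitive MBM classes are bounded.
\end{lemma}

\begin{proof}
All bounds below depend only on the deformation class. Let $z$ be a primitive MBM class. As $z^\perp$ is positive definite, $\|v\|^2=q(v)-2(v,z)^2/q(z)$ defines a Euclidean norm. It satisfies $|(u,v)|\le\|u\|\,\|v\|$, and $\Lambda$ has covolume $|\disc\Lambda|^{1/2}$.

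\emph{Step 1.} Let independent $v_1,\dots,v_4\in\Lambda$ realize the successive minima $\lambda_1\le\dots\le\lambda_4$. There are no isotropic planes, so $\lambda_2\ge1$. Some $(v_1,v_i)$ is non-zero, so $\lambda_1\lambda_4\ge1$. Minkowski's second theorem then bounds $\lambda_3$. Hence the Gram matrix of $q$ on $v_1,v_2,v_3$ lies in a finite set. The span of these vectors contains positive vectors, so it is spanned by primitive positive vectors of bounded norm. Two of them, $h_1$ and $h_2$, are independent modulo $z$.

\emph{Step 2.} Let $h$ be $h_1$ or $h_2$, and let $L$ be the saturation of $\bbZ h+\bbZ z$. We find a vector $w\in L$ of bounded norm which is not proportional to $h$.

Since $q(h)$ is bounded, $h$ lies in one of finitely many $\Mon$-orbits. The manifolds on which $h$ or $-h$ is ample give a dense Zariski open subset of the curve $\MM_h$ \cite[Theorem 1.10]{Ma}. If the image of $\DD_L$ meets the finite complement of this subset, then $(h,L)$ lies in one of finitely many $\Mon$-orbits. In that case a generator $w$ of $L\cap h^\perp$ has bounded square, and $\|w\|^2=-q(w)\|h\|^2/q(h)$ is bounded.

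Otherwise, after changing the sign of $h$ if necessary, there is a manifold $M$ with $\NS(M)=L$ and $h$ ample. By Matsusaka's theorem a bounded multiple $H$ of $h$ is very ample. Choose a $\|\cdot\|$-orthonormal basis $e_0,e_1$ of $L\otimes\bbR$ with $e_1\in\bbR z$, so that $q(ae_0+be_1)=a^2-b^2$. No ample class is orthogonal to $z$, so we can choose the signs to make every non-zero nef class a positive multiple of $e_0-te_1$ for some $0\le t\le1$.

Take a rational class $ae_0+be_1$ with $1<b<a<2$. It is not nef. It lies in the positive cone, so it is big \cite{Hu} and is the class of an effective $\bbQ$-divisor $E$. By the Fujiki relation $E\cdot H^{\dim M-1}$ is bounded, and this number bounds the multiplicity of $E$ at every point. So $(M,\tau E)$ is klt for some $\tau>0$ depending only on the deformation class \cite[Proposition 9.5.13]{La}. The cone theorem \cite[Theorem 3.7]{KM} gives a curve $C$ spanning an extremal ray, with
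\[
0<-E\cdot C\le2\dim M/\tau .
\]
The class in $\Lambda^*\cap(L\otimes\bbQ)$ dual to $C$ is orthogonal to a non-zero nef class. It therefore equals $c(e_1-te_0)$ with $0\le t\le1$, and $-E\cdot C=c(b+ta)$. Thus $c$ is positive and bounded. The vector $w=|\disc\Lambda|\,c(e_1-te_0)\in L$ has bounded norm and $q(w)\le0$, as required.

\emph{Step 3.} Let $w_1,w_2$ be the vectors found for $h_1,h_2$. The vectors $h_1,w_1,h_2,w_2$ span the same three-dimensional space as $z,h_1,h_2$, and $q$ is non-degenerate on it. The linear relation among them spans the kernel of their Gram matrix, which lies in a finite set. So there is a non-trivial relation $a_1h_1+b_1w_1=a_2h_2+b_2w_2$ with bounded integer coefficients. Its two sides are non-zero and lie in both planes, hence in $\bbZ z$. So $\|z\|^2=-q(z)$ is bounded.
\end{proof}

\subsection{The enlarged Nikulin--Vinberg locus}\label{sec_NV}

Call a primitive Lorentzian sublattice $L\subset\Lambda$ \emph{small} if its rank $\rho$ is at least three and $|\disc L|<(e^{25\rho^2}N)^\rho$. The small sublattices form finitely many $\Mon$-orbits.

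A small $L$ containing $h$ is determined by the negative definite lattice $L\cap\Lambda_h$, whose discriminant is at most $d\,|\disc L|$ in absolute value. So $L\cap\Lambda_h$ belongs to one of finitely many isometry classes. Since $\Mon_h$ has finite index in $\rmO(\Lambda_h)$, the small sublattices containing $h$ form finitely many $\Mon_h$-orbits, just as in \cite[Section 2.1]{ASV}.

\begin{definition}\label{def_X}
Let $L_1,\dots,L_m$ represent these orbits. We define $\XX_i\subset\MM_h$ as the image of $\DD_{L_i}$. It has codimension at least two.
\end{definition}

\subsection{Admissible divisors}

Let $\mathcal P$ be the set of primes $p\equiv-1\pmod{8d\cdot N!}$. Let $\mathcal E$ be the set of positive integers whose valuation is even at every $p\in\mathcal P$. The upper density of $\mathcal E$ is at most $\prod_{p\in\mathcal P}(1-p^{-1}+p^{-2})$, which is zero by Dirichlet's theorem.

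\begin{definition}\label{def_Y}
A negative vector $v\in\Lambda_h$ is \emph{admissible} if $-q(v)\notin\mathcal E$. This depends only on the line $\bbQ v$. The divisors $\YY_j$ are the images in $\MM_h$ of the sets $v^\perp\cap\DD_h$ with $v$ admissible.
\end{definition}

The local obstruction in the next lemma is the one used in \cite[Section 2.2]{ASV}.

\begin{lemma}\label{lem_binary}
If $\NS(M)\otimes\bbQ=\bbQ h+\bbQ v$ with $v$ admissible, then $\Aut(M)$ contains an element of positive entropy.
\end{lemma}

\begin{proof}
Let $q(v)$ have odd valuation at $p\in\mathcal P$. By quadratic reciprocity $d,1,2,\dots,N$ are non-zero squares modulo $p$, while $-1$ is not a square. In $q(ah+bv)=da^2+q(v)b^2$, with $a,b\in\bbQ$, the first term is zero or has even valuation, and the second is zero or has odd valuation. So the form is anisotropic. If it took a value $-k$ with $k\in\{1,\dots,N\}$, then $a$ would be a $p$-adic unit and $-k\equiv da^2\pmod p$, which is impossible.

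By (A), the ample cone is all of $\CC$. An anisotropic binary Lorentzian lattice has an isometry with an eigenvalue greater than one. A power of it lies in $\Gamma_1$ and is induced by an automorphism, by (B). This automorphism has positive entropy by Yomdin's theorem.
\end{proof}

\subsection{Strong density}

We follow Oguiso's method \cite{Og} of approximating a real hyperplane by rational ones. The homogeneous dynamics used in \cite{ASV} is not needed, because admissibility is implied by a congruence.

\begin{proposition}\label{prop_density}
Let $b_2\ge4$, let $U$ be a disc, and let $f\colon U\to\DD_h$ be holomorphic and non-constant. For $t$ in a dense subset of $U$ there is an admissible $v$ with $f(t)\in v^\perp$ and $f(U)\not\subset v^\perp$.
\end{proposition}

\begin{proof}
Take $p\in\mathcal P$ not dividing $\disc\Lambda_h$. As $\rk\Lambda_h\ge3$, there are $v_0,u\in\Lambda_h$ with $p\mid q(v_0)$ and $p\nmid(v_0,u)$. Replacing $v_0$ by $v_0+pu$ if necessary, we may assume that $p^2\nmid q(v_0)$. Every negative vector in $v_0+p^2\Lambda_h$ is then admissible. The lines through the points of a translate of a full lattice are dense in projective space. So the admissible lines are dense among the negative lines of $\Lambda_h\otimes\bbR$.

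Lift $f$ to a holomorphic map $\sigma\colon U\to\Lambda_h\otimes\bbC$, and fix $t_0\in U$. The real vectors orthogonal to $\sigma(t_0)$ form a negative definite subspace $W\subset\Lambda_h\otimes\bbR$. The only points of $\DD_h$ orthogonal to $W$ are $f(t_0)$ and its conjugate. So for some $w\in W$ the function $(w,\sigma(t))$ has an isolated zero at $t_0$. Approximate $w$ by real multiples of admissible vectors $v$. The functions $(v,\sigma(t))$ are eventually not identically zero, and by Hurwitz's theorem they have zeros tending to $t_0$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm_large}}

Put $S=\NS(M)$, and let $P$ be an $N$-chamber in the ample cone. By Lemma \ref{lem_csp} and Theorem \ref{thm_lattice}, every $\Gamma_k$ is transitive on the $N$-chambers.

\emph{Part 2.} Let $f\colon M\dashrightarrow M'$ be birational, with $M'$ hyperk\"ahler and hence projective. The pullback of the ample cone of $M'$ is open in $\CC$, so it meets an $N$-chamber $P'$. Choose $\gamma\in\Gamma_1$ with $\gamma P'=P$. Then $\gamma\circ f^*$ takes an ample class to an ample class, and $M\simeq M'$ by (B).

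\emph{Part 3.} Let $g\in\Mon$ be a Hodge isometry. Choose $\gamma\in\Gamma_k$ with $\gamma gP=P$. By (B), $\gamma g$ is induced by an automorphism, and $\gamma g\equiv g\pmod k$. This applies in particular to every $g$ coming from $\Bir(M)$.

\emph{Part 1.} The previous argument also applies to every $g\in\Gamma_1$. Consider a polynomial on $\mathrm{End}(S)$ with integer coefficients that vanishes on the image of $\Aut(M)$. Its values on $\Gamma_1$ are divisible by every $k$, so they are zero. The Zariski closure of the image of $\Aut(M)$ is defined over $\bbQ$, so it contains $\Gamma_1$. By Borel's density theorem it contains $\SO(S\otimes\bbC)$.

The Tits alternative now gives a non-abelian free subgroup. The trace is non-constant on the irreducible variety $\SO(S\otimes\bbC)$, so it takes infinitely many integer values on $\Aut(M)$. Some automorphism therefore has an eigenvalue of modulus greater than one, and it has positive entropy.

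\emph{Part 4.} By (B), the stabilizer of $P$ in $\Gamma_1$ lies in the image of $\Aut(M)$. Theorem \ref{thm_lattice} gives the required bound for its critical exponent. \qed

\subsection{Proof of Theorem \ref{thm_main}}

We use the $\XX_i$ and $\YY_j$ of Definitions \ref{def_X} and \ref{def_Y}.
\begin{enumerate}
\item By Theorem \ref{thm_large}, $\NS(M)$ is small. We have $[M]\in\XX_i$ exactly when $\NS(M)$ contains a $\Mon_h$-translate of $L_i$, and a very general point of $\XX_i$ has N\'eron--Severi lattice isometric to $L_i$. So the two conditions on $i$ together say that $\NS(M)$ lies in the orbit of $L_i$. This holds for exactly one $i$.
\item Locally, $\MM_h$ is the quotient of an open subset of $\DD_h$ by a finite group. Hence, near any point, a non-constant holomorphic map from a disc to $\MM_h$ lifts to $\DD_h$ after a finite branched covering. Strong density follows from Proposition \ref{prop_density}. The set of density zero is $\mathcal E$.
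\item Let $[M]\in\YY_j\setminus\XX$. If $\rk\NS(M)=2$, we apply Lemma \ref{lem_binary}. Otherwise $\NS(M)$ has rank at least three and is not small, and we apply Theorem \ref{thm_large}. \qed
\end{enumerate}

\subsection{Proof of Corollary \ref{cor_main}}

The family is non-isotrivial, so $b_2\ge4$. Any open ball $B_0\subset B$ contains a holomorphic disc $U$ on which the period map $f$ is non-constant. Let $S_0$ be the lattice of classes that have type $(1,1)$ on all of $U$. A class outside $S_0$ has type $(1,1)$ only on a closed discrete subset of $U$. So $S_0=\NS(M_t)$ for very general $t\in U$. In particular $S_0$ contains a primitive positive class $h$, and $f$ maps $U$ to $\DD_h$.

We claim that a compact set $K\subset U$ contains only finitely many $t$ for which $\NS(M_t)$ is small and different from $S_0$. For such $t$, the lattice $\NS(M_t)\cap\Lambda_h$ belongs to a finite list by Section \ref{sec_NV}. It is therefore generated by negative vectors of bounded square, and one of these, $v$, is not in $S_0$. Only finitely many negative vectors of bounded square in $\Lambda_h$ are orthogonal to a point of the compact set $f(K)$. So there are finitely many possible $v$, and each accounts for finitely many $t\in K$.

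By this claim and Proposition \ref{prop_density}, there is a point $t\in U$ such that $\NS(M_t)$ is not small and contains an admissible vector outside $S_0$. If $\rk\NS(M_t)=2$, Lemma \ref{lem_binary} gives an automorphism of positive entropy. Otherwise Theorem \ref{thm_large} applies. This proves the first assertion.

Since $\rk\NS(M_t)>\rk S_0$, the second assertion follows if we can choose $U$ with $\rk S_0\ge2$. This is automatic when the very general fibre has Picard number at least two. In the other case, shrink $B_0$ so that the period map has constant rank at least two, and choose a positive $h$ of type $(1,1)$ on all of $B_0$. As above, some $v\notin\bbQ h$ has type $(1,1)$ at a point of $B_0$. The locus where it has this type has codimension at most one, while the fibres of the period map have codimension at least two. So we can take $U$ inside that locus. \qed

\subsection{Proof of Corollary \ref{cor_models}}

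Put $S=\NS(M)$. The hyperplanes orthogonal to MBM classes of $S$ divide $\CC$ into components. Let $\nu(S)$ be the number of $\Gamma_1$-orbits of these components. By (A) and (B), $M$ has at most $\nu(S)$ birational models.

If $\rk S=1$, then $\nu(S)=1$. The same holds if $\rk S\ge3$ and $S$ is not small, by Theorem \ref{thm_lattice}. In general $\nu(S)$ is finite, because $\Gamma_1$ has a rational polyhedral fundamental domain and such a domain meets only finitely many $N$-walls \cite{MY}. Moreover $\nu(S)$ depends only on the $\Mon$-orbit of $S$, so it is bounded on the small sublattices.

It remains to treat a lattice $S$ of rank two containing an MBM class. Every component is then adjacent to a wall, so it suffices to bound the number of $\Gamma_1$-orbits of primitive $z\in S$ with $-N\le q(z)<0$. Such a $z$ extends to a positively oriented basis $z,w$ with $0\le(z,w)<-q(z)$, and then $q(w)$ is determined by the discriminant. So there are at most $N^2$ orbits under $\SO(S)$. The group $\SO(S)/\{\pm1\}$ is cyclic. It is therefore enough to show that a bounded power of each $g\in\SO(S)$ lies in $\Gamma_1$.

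Let $G$ be a Gram matrix of $S$, and let $k\le N$ be the greatest common divisor of its entries. Passing to a bounded power, we may assume that $g\equiv1\pmod k$. The matrix $(g-g^{-1})G^{-1}$ is skew-symmetric, so it equals $cJ$, where $c\in\bbQ$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since $cJG=g-g^{-1}\equiv0\pmod k$, we have $c\in\bbZ$. Thus $(g^2-1)G^{-1}$ is integral, which means that $g^2$ acts trivially on $S^*/S$. So $g^2$ extends to $\Lambda$ by the identity on $S^\perp$, and a bounded power of the extension lies in $\Mon$. \qed

\end{document}
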